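# Exponential volumes of moduli spaces of surface group representations in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** In higher rank, a Hitchin component has infinite symplectic volume modulo the mapping class group. We weight this volume by $e^{-t\mathcal A}$, where $\mathcal A$ is the least area of an equivariant surface in the symmetric space. The resulting exponential volume is finite for every semisimple group, on every domain where the mapping class group acts properly. In rank one the unweighted volume is already finite. For every split group of rank at least two, the volume of $\{\mathcal A\le a\}$ in the Hitchin moduli space is asymptotic to $c\,a^{(g-1)\dim G}$ with $c>0$. If minimal surfaces are counted with signs, the volume is exactly a polynomial whose coefficients are intersection numbers on $\overline{\mathcal M}_g$. In rank two this polynomial is the volume itself.

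## 1. Introduction

Goncharov and Sun [GS] showed that moduli spaces of crowned hyperbolic surfaces, which have infinite volume, admit a version of Mirzakhani's theory [Mi] once the volume form is multiplied by $e^{-W}$, where $W$ is an area. Their spaces and potentials make sense for every split group. Their finiteness theorem, however, rests on the finite volume of the moduli space of the uncrowned core. In higher rank this fails already for closed surfaces [LMc, CJ]. This paper treats that problem.

### Setting

Let $S$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\Gamma$, Teichmüller space $\mathcal T$ and mapping class group $\mathrm{Mod}$. Let $G$ be the group of real points of a connected semisimple adjoint group. Fix a positive multiple $B$ of the Killing form, and let $\mathbb X$ be the symmetric space with the induced metric. Put
$$m=3g-3,\qquad N=(g-1)\dim G .$$

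Let $\mathcal R$ be the manifold of conjugacy classes of representations $\Gamma\to G$ that are irreducible and have trivial centralizer in $G_{\mathbb C}$. It has dimension $2N$. It carries Goldman's symplectic form $\omega(\alpha,\beta)=\int_SB(\alpha\wedge\beta)$ [Go] and the measure $d\rho=|\omega^N|/N!$. Define
$$E(X,\rho)=\inf_f\ \tfrac12\int_X|df|^2,\qquad \mathcal A(\rho)=\inf_{X\in\mathcal T}E(X,\rho),$$
where $f:\widetilde X\to\mathbb X$ ranges over continuous $\rho$-equivariant $W^{1,2}$ maps. Thus $\mathcal A(\rho)$ is the infimum of the areas of equivariant surfaces. Critical points of $E(\cdot,\rho)$ are equivariant minimal surfaces.

Let $\mathcal U\subset\mathcal R$ be an invariant open set on which $\mathrm{Mod}$ acts properly. The Anosov representations in $\mathcal R$ are an example [L2, GW]. Put
$$V_{\mathcal U}(a)=\operatorname{vol}\big(\{\rho\in\mathcal U:\mathcal A(\rho)\le a\}/\mathrm{Mod}\big),\qquad Z_{\mathcal U}(t)=\int_{\mathcal U/\mathrm{Mod}}e^{-t\mathcal A}\,d\rho .$$
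Integrals over quotients are taken in the stack sense.

### Previous results

The previously known higher-rank finiteness results of which I am aware concern $\mathrm{SL}_3(\mathbb R)$.

- Sun [Su] studied the volumes of sets of convex projective structures with bounded projective invariants or bounded area. He asked for their leading term and for an intersection theory.
- Li, Liu, Su and Sun proved polynomial upper bounds for sublevel sets of the Hilbert area, on closed and bordered surfaces (see [Cao, §1.1]).
- Cao [Cao] obtained an exact formula for closed surfaces, by localization for the circle action on cubic differentials.

Cao's proof uses Wang's scalar equation and the uniqueness of the minimal surface. Uniqueness holds in rank two [Sc, L3] and fails in rank at least three [SS].

### New results

**Theorem A (finiteness).** *For every $G$ and $\mathcal U$, we have $V_{\mathcal U}(a)\le Ce^{C\sqrt a}$. Hence $Z_{\mathcal U}(t)<\infty$ for all $t>0$.*

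*If $G$ has real rank one, then $\mathcal U/\mathrm{Mod}$ has finite volume. In particular, the convex cocompact representations in $\mathcal R$ have finite volume modulo $\mathrm{Mod}$.*

Now let $G$ be split of rank $r\ge2$, with degrees $2=d_1\le\dots\le d_r$. Let $\mathrm{Hit}\subset\mathcal R$ be the Hitchin component, and write $V=V_{\mathrm{Hit}}$. Normalize $B$ so that the principal hyperbolic plane in $\mathbb X$ has curvature $-1$. Put
$$a_0=4\pi(g-1),\qquad w=\prod_{i=2}^rd_i^{(2d_i-1)(g-1)} .$$
In terms of the Hodge classes $\lambda_j$ and the classes $\kappa_k$ on $\overline{\mathcal M}_g$, define
$$\Xi=\prod_{i=2}^r\Big(\sum_{j=0}^g\frac{\lambda_j}{d_i^{\,j}}\Big)\exp\Big(\sum_{k\ge1}\frac{\kappa_k}{k}\sum_{j=1}^{d_i-1}\Big(\frac j{d_i}\Big)^k\Big),$$
and let $\Xi_k$ be its component in $H^{2k}$.

For almost every $\rho\in\mathrm{Hit}$, the Euler characteristic $\chi_a(\rho)$ of $\{X\in\mathcal T:E(X,\rho)\le a\}$ counts the minimal surfaces of area at most $a$, each with sign $(-1)^{\mathrm{index}}$.

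**Theorem B (exact formula).** *For every split $G$ of rank at least two and every $b>0$,*
$$\int_{\mathrm{Hit}/\mathrm{Mod}}\chi_{a_0+b}(\rho)\,d\rho=\frac1w\sum_{k=0}^{m}\frac{(2\pi b)^{N-m+k}}{(N-m+k)!}\int_{\overline{\mathcal M}_g}\frac{(2\pi^2\kappa_1)^{m-k}}{(m-k)!}\,\Xi_k. \tag{1}$$
*The integral converges absolutely. Indeed, the unsigned count of minimal surfaces of area at most $a$ has integral $O(a^N)$.*

*In rank two, the left side of (1) equals $V(a_0+b)$.*

For $\mathrm{SL}_3(\mathbb R)$ this is Cao's formula. For $\mathrm{PSp}_4(\mathbb R)$, split $G_2$ and $\mathrm{PSL}_2(\mathbb R)^2$ it gives new exact volumes. For example, for $\mathrm{PSp}_4(\mathbb R)$ and $g=2$, with $y=\pi b/2$, the standard intersection numbers on $\overline{\mathcal M}_2$ give
$$V(4\pi+b)=\frac{43\pi^6}{2160}\frac{y^7}{7!}+\frac{277\pi^4}{1440}\frac{y^8}{8!}+\frac{1951\pi^2}{2880}\frac{y^9}{9!}+\frac{829}{960}\frac{y^{10}}{10!}.$$
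The intersection number with $k=0$ in (1) is always the Weil–Petersson volume. For $\mathrm{PSL}_2(\mathbb R)^2$, the one with $k=m$ is the Segre number that computes the Masur–Veech volume of quadratic differentials [CMS].

**Theorem C (Weyl law).** *For every split $G$ of rank at least two there is $c=c(G,g)\in(0,\infty)$ such that*
$$V(a)\sim c\,a^{N}\qquad(a\to\infty).$$
*Consequently $Z_{\mathrm{Hit}}(t)\sim c\,N!\,t^{-N}$ as $t\to0$.*

For $\mathrm{PSL}_n(\mathbb R)$ with $n\ge3$, the exponent is $(n^2-1)(g-1)$. Theorem C concerns the actual volume, with no signs or multiplicities.

In rank at least three, I obtain $c$ as an integral and do not evaluate it. Surfaces with boundary are not treated.

## 2. Finiteness

We use four standard facts. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition. A bar denotes conjugation with respect to $\mathfrak g$.

**(F1)** If $d$ is the Teichmüller distance, then $E(Y,\rho)\le e^{2d(X,Y)}E(X,\rho)$. This is the quasiconformal quasi-invariance of energy.

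**(F2)** [Co, H1, Si, L2] For $\rho\in\mathcal R$, the energy is attained by a unique harmonic map, which depends smoothly on $(X,\rho)$.

- By Bochner's formula, this map is $C_X\sqrt E$-Lipschitz for the hyperbolic metric.
- It writes the flat connection as $A+\Phi+\bar\Phi$. Here $A$ is a $\mathfrak k$-connection, $\Phi$ is a holomorphic $\mathfrak p_{\mathbb C}$-valued one-form, and $E=\|\Phi\|^2=i\int B(\Phi\wedge\bar\Phi)$.
- The derivative $d_XE$ is a nonzero constant times the real part of the Hopf differential $B(\Phi,\Phi)$.
- For fixed $X$, the rotation $\Phi\mapsto e^{i\theta}\Phi$ is a circle action on $\mathcal R$ preserving $\omega$ and $E$.

**(F3)** [McM] There is an invariant Kähler metric $\omega_M$ on $\mathcal T$ comparable to the Teichmüller metric. It has bounded curvature and injectivity radius bounded below, and it gives $\mathcal M_g$ finite volume. It has the form $\omega_M=\omega_{WP}+dd^c\varphi_M$, with $\varphi_M$ invariant and $|\varphi_M|\le C(1+|\log\operatorname{sys}X|)$. We write $dX$ for its measure. Throughout, $d^cu=-du\circ J$.

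**(F4)** (Reshetnyak) A geodesic triangle in a $\mathrm{CAT}(\kappa)$ space, $\kappa\le0$, bounds a 1-Lipschitz image of its solid comparison triangle. The map is isometric on each side.

**Lemma 2.1.** *Let $\mathcal R'$ be a union of components of $\mathcal R$. Then*
$$v(a)=\operatorname{vol}\{\rho\in\mathcal R':E(X,\rho)\le a\}$$
*is at most $Ce^{C\sqrt a}$ and does not depend on $X$.*

*Proof.* The manifold $\mathcal R$ is an open subset of the real points of the smooth locus of the affine character variety $\mathfrak X$ of $G_{\mathbb C}$. Goldman's form is algebraic, and $\mathfrak X$ has symplectic singularities [HSS]. So $\omega^N$ extends regularly to a resolution of $\mathfrak X$ defined over $\mathbb R$.

The part of $\mathcal R$ in the ball of radius $T$ of an ambient affine space therefore has finite volume. This volume is an integral in a semialgebraic family, so it grows at most polynomially in $T$ [CLR]. By the Lipschitz bound in (F2), the set $\{E(X,\cdot)\le a\}$ lies in the ball of radius $Ce^{C_X\sqrt a}$. This proves the bound for each $X$.

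Now let $F\in C_c^\infty(\mathbb R)$. By (F1) and the finiteness just proved, we may differentiate under the integral:
$$d_X\int_{\mathcal R'}F(E)\,d\rho=\int_{\mathcal R'}F'(E)\,d_XE\,d\rho .$$
The rotation $\Phi\mapsto i\Phi$ preserves $\mathcal R'$, $E$ and $d\rho$, and changes the sign of $d_XE$. Hence the right side vanishes. ∎

**Proof of Theorem A.** For $a>0$ put
$$I_a(\rho)=\int_{\mathcal T}\big(2-E(X,\rho)/a\big)_+\,dX .$$
If $\mathcal A(\rho)\le a$, then (F1) gives $E(\cdot,\rho)\le\frac32a$ on some Teichmüller ball of radius $1/10$. By (F3), there is a constant $c_g>0$ such that
$$\mathcal A(\rho)\le a\ \Longrightarrow\ I_a(\rho)\ge c_g. \tag{2}$$
For every $\mathrm{Mod}$-invariant Borel function $F\ge0$ on $\mathcal T\times\mathcal U$, Fubini's theorem gives the unfolding identity
$$\int_{\mathcal U/\mathrm{Mod}}\int_{\mathcal T}F\,dX\,d\rho=\int_{\mathcal M_g}\int_{\mathcal U}F\,d\rho\,dX. \tag{3}$$
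Apply this to $F=(2-E/a)_+$. By (2) and Lemma 2.1,
$$V_{\mathcal U}(a)\le 2c_g^{-1}\operatorname{vol}(\mathcal M_g)\,v(2a)\le Ce^{C\sqrt a}.$$
Thus $Z_{\mathcal U}(t)=t\int_0^\infty V_{\mathcal U}(a)e^{-ta}\,da$ is finite.

In rank one, $\mathbb X$ has curvature at most $-\kappa<0$. Take a one-vertex triangulation of $S$. Map its lifted edges equivariantly to geodesics, and fill the triangles using (F4). This gives an equivariant Lipschitz map $f$ of area at most $(4g-2)\pi/\kappa$.

Let $g_0$ be a smooth metric on $S$. In the conformal structure of the measurable metric $f^*g_{\mathbb X}+\varepsilon g_0$, the energy of $f$ is at most the area of that metric. Letting $\varepsilon\to0$ gives $\mathcal A\le(4g-2)\pi/\kappa$ on all of $\mathcal R$. So the total volume is a value of $V_{\mathcal U}$, and is finite. ∎

## 3. The exact formula

From now on $G$ is split. A principal $\mathfrak{sl}_2$ defines a grading $\mathfrak g_{\mathbb C}=\bigoplus\mathfrak g_j$, with lowering element $e_-\in\mathfrak g_{-1}$. Choose a basis of highest weight vectors $e_i\in\mathfrak g_{d_i-1}$, with $B(e_-,e_i)=0$ for $i\ge2$.

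On the bundle $\bigoplus\mathfrak g_j\otimes K_X^j$ consider the Higgs fields
$$\Phi_q=e_-+\sum_iq_ie_i,\qquad q\in\mathcal B_X=\bigoplus_{i=1}^rH^0(X,K_X^{d_i}).$$
They give a diffeomorphism $\mathcal B_X\to\mathrm{Hit}$ [H2]. The Hopf differential is a nonzero multiple of $q_1$. The space of all equivariant minimal surfaces is therefore the holomorphic vector bundle
$$\mathcal Q=\bigoplus_{i\ge2}\mathbb E_{d_i}\longrightarrow\mathcal T,\qquad (\mathbb E_d)_X=H^0(X,K_X^d).$$
It has complex dimension $N$ and a smooth equivariant holonomy map $L:\mathcal Q\to\mathrm{Hit}$. The function $E(\cdot,\rho)$ is proper for $\rho\in\mathrm{Hit}$ [L2, GW], so $L$ is surjective.

Let $\mathbb C^*$ act by $z\cdot q=(z^{d_i}q_i)$. Then
$$\Phi_{z\cdot q}=z\,g_z\Phi_q, \tag{4}$$
where the bundle automorphism $g_z$ acts by $z^j$ on $\mathfrak g_j$. Let $\xi$ generate the circle action. On $\mathcal Q$ put
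$$\sigma=-L^*\omega,\qquad H=E-a_0 .$$
On the zero section, $H=0$ and $\sigma=-\omega_{WP}$ [Go]. Our normalization of $B$ gives the Weil–Petersson form $\sum d\ell\wedge d\tau$ of class $2\pi^2\kappa_1$.

The form $\sigma$ may degenerate. We will compute $\int\sigma^N$ by Duistermaat–Heckman reduction. The main difficulty is the boundary of $\mathcal M_g$. We control it using only a lower bound for $\sigma$ and a $C^0$ bound for its potential.

### 3.1 A lower bound for $\sigma$

The type and moment map statements below are closely related to [ES, CTW]. We give a direct proof, which also yields the estimate.

**Lemma 3.1.** *The form $\sigma$ has type $(1,1)$, is positive definite on the fibers of $\mathcal Q$, and satisfies $\iota_\xi\sigma=-dH$. Moreover*
$$\sigma(u,Ju)\ge-2E\,\|u\|_{\mathrm{Teich}}^2, \tag{5}$$
*where $\|u\|_{\mathrm{Teich}}$ is the Teichmüller norm of the projection of $u$ to $\mathcal T$.*

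*Proof.* Let $\mathcal C\to\mathcal Q$ be the family of curves, with local holomorphic coordinates $t_j$ on the base and $z$ on the fiber. The bundles and the Higgs fields $\Phi=\Phi_z\,dz$ are holomorphic on $\mathcal C$. The harmonic metrics form a smooth metric over $\mathcal C$, with Chern connection $\mathbf A$.

Choose a smooth complement to the vertical subbundle of $T^{1,0}\mathcal C$, spanned locally by $\partial_{t_j}+a_j\partial_z$. Extend $\Phi$ to the form
$$\phi=\Phi_z\Big(dz-\sum a_j\,dt_j\Big).$$
The connection $\mathbf D=\mathbf A+\phi+\bar\phi$ is flat on each fiber. If $v\in T^{1,0}\mathcal Q$ has horizontal lift $\tilde v$, then $dL(v)$ is represented by $\beta=\iota_{\tilde v}F_{\mathbf D}|_X$. The terms of the curvature contribute as follows.

- $F_{\mathbf A}$ has type $(1,1)$ and contributes a $\mathfrak k_{\mathbb C}$-valued $(0,1)$-form $\eta$.
- $\partial_{\mathbf A}\phi$ contributes a $\mathfrak p_{\mathbb C}$-valued $(1,0)$-form $\psi$. Its coefficient is $\nabla_{\tilde v}\Phi_z$ plus a multiple of $\Phi_z$.
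- $\bar\partial\phi=-\Phi_z\sum\bar\partial a_j\wedge dt_j$ contributes $\mu\Phi$. Here $\mu=\bar\partial\tilde v|_X$ is a Beltrami differential representing the projection of $v$.
- The rest contributes nothing. Each term of $d_{\mathbf A}\bar\phi$ has type $(0,2)$ or contains some $d\bar t_j$, and $\phi,\bar\phi$ vanish on $\tilde v$.

Thus $\beta=\eta+\psi+\mu\Phi$. Since $B(\Phi,\Phi)$ vanishes identically on $\mathcal C$, we have $B(\psi,\Phi)=0$ pointwise. So $B(\beta\wedge\beta')=0$ for any two vectors of type $(1,0)$, and $\sigma$ has type $(1,1)$.

The form $B$ is negative on $\mathfrak k$ and positive on $\mathfrak p$. For $u=v+\bar v$ we obtain
$$\sigma(u,Ju)=2i\int_XB(\beta\wedge\bar\beta)=2\big(\|\eta\|^2+\|\psi\|^2-\|\mu\Phi\|^2\big)\ge-2E\|\mu\|_\infty^2 .$$
Every smooth representative $\mu$ arises from some choice of complement. Taking the infimum of $\|\mu\|_\infty$ gives (5). For nonzero vertical $v$ we may take $\mu=0$, and $\beta\ne0$ by Hitchin's theorem. This gives positivity on the fibers.

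Finally put $\Psi=\Phi+\bar\Phi$. By (4), $dL(\xi)$ is represented by $i\Phi-i\bar\Phi=-*\Psi$. Represent an arbitrary tangent vector $u$ by a variation $\dot A+\dot\Psi$. In $E=\frac12\int B(\Psi\wedge*\Psi)$, the variation of $*$ contributes nothing because the Hopf differential vanishes. Hence
$$dH(u)=\int B(\dot\Psi\wedge*\Psi)=-\sigma(\xi,u).\qquad∎$$

### 3.2 The potential

The field $\xi'=-J\xi$ generates $q\mapsto e^s\cdot q$. By Lemma 3.1, $dH(\xi')=\sigma(\xi',J\xi')>0$ off the zero section. In particular $H\ge0$. Also $\iota_{\xi'}\sigma=d^cH$, so $\mathcal L_{\xi'}\sigma=dd^cH$. Integrating along the flow gives
$$\sigma=-\omega_{WP}+dd^c\mathcal K,\qquad \mathcal K(q)=\int_0^1H(t\cdot q)\,\frac{dt}t\ \ge0. \tag{6}$$

Using the hyperbolic metric, put $\|q\|=\max_i\sup_X|q_i|^{1/d_i}$ and $\delta=\min(1,\operatorname{sys}X)$.

**Lemma 3.2.** *There is a constant $C$, independent of $X$, such that:*

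1. *$\mathcal K(q)\le C$ whenever $\|q\|\le1$;*
2. *$\|q\|^2\le C\delta^{-2}E(q)$ for all $q$.*

*Proof.* (1) Let $h_0$ be the harmonic metric for $q=0$. It is induced by the hyperbolic metric. Let $M(h)$ be Donaldson's functional of the holomorphic adjoint bundle, with $M(h_0)=0$. Scale it so that harmonic metrics are the critical points of
$$M(h)+\tfrac12\|\Phi_q\|_h^2 .$$
This functional is convex along geodesics in the space of metrics, so harmonic metrics minimize it [Si]. Call the minimum $\mathcal D(q)$.

The cocycle identity for Donaldson's functional gives $M(g_{e^s}^*h)=M(h)+cs$, with $c$ independent of $h$ and $s$. By (4),
$$\mathcal D(e^s\cdot q)=\min_h\big(M(h)+\tfrac12e^{2s}\|\Phi_q\|_h^2\big)-cs .$$
Differentiating at the minimizer gives $\frac d{ds}\mathcal D(e^s\cdot q)=E(e^s\cdot q)-c$. The case $q=0$ shows that $c=a_0$. Hence $\mathcal K(q)=\mathcal D(q)-\mathcal D(0)$. Using $h_0$ as a test metric,
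$$\mathcal K(q)\le\tfrac12\big(\|\Phi_q\|_{h_0}^2-\|\Phi_0\|_{h_0}^2\big)\le C\sum_i\int_X|q_i|^2\,dA_{\mathrm{hyp}} .$$
The hyperbolic area of $X$ is $a_0$, so (1) follows.

(2) Each $q_i$ is the value on $\Phi_q$ of a fixed invariant polynomial of degree $d_i$ [H2]. So $|q_i|^{2/d_i}\le C|\Phi_q|^2$ pointwise, for the harmonic metric. Apply the sub-mean value inequality on an embedded hyperbolic disc of radius $\delta/2$, centered at a maximum of $|q_i|$. ∎

### 3.3 No mass escapes to the boundary

Let $\overline P$ be a compact Kähler orbifold of dimension $n$, and let $P$ be the complement of a divisor. Put $\Lambda=-\log|s|$, where $s$ is the defining section of the divisor, measured in a smooth metric scaled so that $\Lambda\ge2$. Then $dd^c\Lambda$ extends smoothly to $\overline P$.

Call a form $T$ on $P$ *tame* if $T=\theta+dd^c\varphi$, where $\theta$ is a smooth closed real $(1,1)$-form on $\overline P$, and $\varphi$ is smooth on $P$ with $|\varphi|\le C\log\Lambda$. The next lemma is an elementary case of the full-mass principle of pluripotential theory.

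**Lemma 3.3.** *If the forms $T_j=\theta_j+dd^c\varphi_j$ are tame and semipositive, then*
$$\int_PT_1\cdots T_n=\int_{\overline P}\theta_1\cdots\theta_n .$$

*Proof.* We prove the following by induction on $j$. For all smooth closed real $(1,1)$-forms $\beta_i$ on $\overline P$, the form $T_1\cdots T_j\beta_{j+1}\cdots\beta_n$ is absolutely integrable, and its integral is unchanged when each $T_i$ is replaced by $\theta_i$.

By linearity we may assume that the $\beta_i$ are Kähler. Then $\Theta=T_1\cdots T_{j-1}\beta_{j+1}\cdots\beta_n$ is closed and positive.

Choose a smooth convex nonincreasing function $\tau$ with $\tau(0)=1$ and $\tau=0$ on $[1,\infty)$. The functions $\tau_\varepsilon=\tau(\varepsilon\Lambda)$ have compact support in $P$ and increase to $1$ as $\varepsilon\downarrow0$. By convexity, $dd^c\tau_\varepsilon\ge-\varepsilon\beta$ for a fixed Kähler form $\beta$.

Since $\int dd^c\tau_\varepsilon\wedge\Theta=0$, the induction hypothesis gives
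$$\int|dd^c\tau_\varepsilon\wedge\Theta|\le2\varepsilon\int\beta\wedge\Theta=O(\varepsilon).$$
Therefore
$$\int\tau_\varepsilon(T_j-\theta_j)\wedge\Theta=\int\varphi_j\,dd^c\tau_\varepsilon\wedge\Theta=O\big(\varepsilon\log(1/\varepsilon)\big).$$
Apply monotone convergence to $T_j\wedge\Theta$ and dominated convergence to $\theta_j\wedge\Theta$. This completes the induction. ∎

### 3.4 Proof of Theorem B

**Reduction.** Extend $\mathbb E_d$ over $\overline{\mathcal M}_g$ as the direct image of the $d$-th power of the dualizing sheaf. This extends $\mathcal Q/\mathrm{Mod}$ to a vector bundle $\overline{\mathcal Q}$. Let
$$\overline P=(\overline{\mathcal Q}\setminus0)/\mathbb C^* .$$
It is a projective orbifold of dimension $N-1$. Let $P$ be its part over $\mathcal M_g$.

Choose a smooth positive function $|q|$ on $\overline{\mathcal Q}\setminus0$ with $|z\cdot q|=|z||q|$. Then $dd^c\log|q|$ descends to $\overline P$ and represents $2\pi\zeta$, where $\zeta=c_1(\mathcal O(1))$.

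For $b>0$ and $q\ne0$, put
$$\mathcal K_b(q)=\min_{s\in\mathbb R}\big(\mathcal K(e^s\cdot q)-bs\big).$$
The function $H(e^s\cdot q)$ increases from $0$ to $\infty$ with positive derivative. So the minimum is attained at the unique $s$ with $H(e^s\cdot q)=b$, and $\mathcal K_b$ is smooth. Since $\mathcal K_b(z\cdot q)=\mathcal K_b(q)+b\log|z|$, the form
$$\sigma_b=-\omega_{WP}+dd^c\mathcal K_b$$
descends to $P$.

The function $\mathcal K-\mathcal K_b$ is nonnegative and vanishes on $\{H=b\}$, so its differential vanishes there. By (6), $\sigma$ and $\sigma_b$ have the same pullback to $\{H=b\}$.

The tangent space of $\mathcal Q\setminus0$ is the $\sigma$-orthogonal sum of $\mathbb C\xi$ and the complex subspace $\ker dH\cap\ker d^cH$. The latter maps isomorphically to the tangent space of $P$. This has two consequences. First, with complex orientations,
$$\int_{\{H\le b\}/\mathrm{Mod}}\frac{\sigma^N}{N!}=2\pi\int_0^b\int_P\frac{\sigma_s^{N-1}}{(N-1)!}\,ds. \tag{7}$$
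This identity holds for absolute values, and hence as written once those are integrable. Second, by (5) and (F3),
$$T_b:=\sigma_b+T_b'\ge0,\qquad\text{where }T_b'=C(a_0+b)\,\omega_M .$$

**Tameness.** Taking $s=-\log\|q\|$ and using Lemma 3.2(1) bounds $\mathcal K_b$ from above. Using $\mathcal K\ge0$ and Lemma 3.2(2) at the minimizing $s$ bounds it from below:
$$-b\log\big(C\delta^{-1}\sqrt{a_0+b}\,\big)\le\mathcal K_b(q)-b\log\|q\|\le C .$$

We use the standard description of the hyperbolic metric in plumbing coordinates [W2]. It gives $\delta^{-1}\le C\Lambda$. It also shows that the hyperbolic norm on the dualizing sheaf lies between $C^{-1}$ and $C\Lambda$ times a smooth norm. Hence $\big|\log\|q\|-\log|q|\big|\le C\log\Lambda$, and
$$\big|\mathcal K_b-b\log|q|\big|\le C_b\log\Lambda .$$

The Weil–Petersson form extends over $\overline{\mathcal M}_g$ with continuous local potentials and class $2\pi^2\kappa_1$ [W1, W2]. Together with (F3), this shows that $T_b$ and $T_b'$ are tame.

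We have $|\sigma_b^{N-1}|\le(T_b+T_b')^{N-1}$. Lemma 3.3 therefore gives
$$\int_P|\sigma_b^{N-1}|\le C(a_0+b)^{N-1},\qquad \int_P\sigma_b^{N-1}=\int_{\overline P}(2\pi b\zeta-2\pi^2\kappa_1)^{N-1}. \tag{8}$$

**Evaluation.** Let $x_j$ be the Chern roots of $\overline{\mathcal Q}$, and let $w_j$ be their weights. We have $\prod(w_j\zeta+x_j)=0$, and $\zeta^{N-m-1}$ has integral $1/w$ on a fiber. So $\zeta^{N-m-1+k}$ pushes forward to $(-1)^k/w$ times the degree $k$ part of $\prod(1-x_j/w_j)^{-1}$.

This product equals $\Xi$. Indeed, Grothendieck–Riemann–Roch gives, for $k\ge1$,
$$k!\operatorname{ch}_k\mathbb E_d=k!\operatorname{ch}_k\mathbb E_1+\kappa_k\sum_{j=1}^{d-1}j^k,$$
and $c(\mathbb E_1^\vee)^{-1}=c(\mathbb E_1)$ [Mu]. Substituting into (7) and (8), we find that
$$(-1)^m\int_{\{H\le b\}/\mathrm{Mod}}\frac{\sigma^N}{N!}$$
is the right side of (1).

**Signs.** In Hitchin's coordinates, $d_XE$ is a multiple of $\operatorname{Re}q_1$. So it cuts out $\mathcal Q\subset\mathcal T\times\mathrm{Hit}$ transversally. It follows that $L$ is a local diffeomorphism exactly where the Hessian of $E(\cdot,\rho)$ is nondegenerate. Since $\mathcal Q$ is connected, the sign of $(-1)^m\sigma^N$ at such points is $(-1)^{\mathrm{index}}$, up to one global sign.

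At a point of the zero section, $\sigma$ has $m$ negative and $N-m$ positive complex directions. The index there is zero, because $E=a_0$ is the minimum. So the global sign is $+$.

By Sard's theorem, $E(\cdot,\rho)$ is a proper Morse function for almost every $\rho$. The change of variables formula for $L$ and Morse theory now give (1). The first estimate in (8) bounds the unsigned count. In rank two the minimum is the only critical point [Sc, L3], so $\chi_a$ is almost everywhere the indicator function of $\{\mathcal A\le a\}$. ∎

The same reduction applies to the vector space $\mathcal B_X$ for fixed $X$. There $\mu=0$ and $*$ does not vary, so Lemma 3.1 needs no condition on the Hopf differential. There is also no boundary. The result is
$$v(a):=\operatorname{vol}\{\rho\in\mathrm{Hit}:E(X,\rho)\le a\}=\frac{(2\pi(a-a_0))^N}{2^m\,w\,N!}\qquad(a\ge a_0). \tag{9}$$

## 4. The Weyl law

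We construct a scaling limit of Goldman measure and show that energy converges in this limit. The key step is that almost every limit point fills the surface, so that its energy is still proper on $\mathcal T$.

### 4.1 Preliminaries

Fix $X_0\in\mathcal T$. For $\rho\in\mathrm{Hit}$ and $\gamma\ne1$, the element $\rho(\gamma)$ is conjugate to the exponential of a point of the open Weyl chamber in a Cartan subspace $\mathfrak a$ [L1, FG]. Let $\ell_\rho(\gamma)>0$ be the sum of the positive roots at that point. It is uniformly comparable to the translation length of $\rho(\gamma)$ in $\mathbb X$.

The cross ratios of $\rho$ associated with the fundamental weights are positive [BGLPW]. By [MZ], there is therefore a geodesic current $\mu_\rho$ with
$$i(\mu_\rho,\gamma)=\ell_\rho(\gamma)\quad\text{for all }\gamma .$$
These intersection numbers determine the current [Ot].

Choose a finite set $\mathcal F\subset\Gamma$ that fills $S$ and for which the functions $t_\gamma=\operatorname{tr}\operatorname{Ad}\rho(\gamma)$, $\gamma\in\mathcal F$, define a proper map on $\mathfrak X$ [Vi]. Put
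$$|\rho|=\log\Big(2+\sum_{\gamma\in\mathcal F}t_\gamma\Big)\asymp1+i(\mu_\rho,\mathcal F).$$
The set $\mathrm{Hit}$ is a connected component of $\mathfrak X(\mathbb R)$ [H2, RS], so it is closed and semialgebraic.

**Lemma 4.1.** *We have $E(X_0,\rho)\asymp|\rho|^2$. For each simple closed geodesic $\gamma$ on $X_0$, there is an equivariant $C_\gamma|\rho|$-Lipschitz map $\widetilde X_0\to\mathbb X$ taking a lift of $\gamma$ at constant speed onto an axis of $\rho(\gamma)$.*

*Proof.* The bound $|\rho|^2\le CE$ follows from (F2) and $E\ge a_0$.

Fix a finite symmetric generating set of $\Gamma$. Among representatives of $\rho$ with $\rho(\gamma)\in\exp\mathfrak a$, take the infimum of the largest adjoint norm of a generator. This is a semialgebraic function on $\mathrm{Hit}$. It is locally bounded because $\rho(\gamma)$ is regular. By the Łojasiewicz inequality, it is at most $e^{C|\rho|}$.

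Thus some point on an axis of $\rho(\gamma)$ is moved at most $C|\rho|$ by each generator. Take a one-vertex triangulation of $S$ with $\gamma$ as an edge. Send a lift of the vertex to this point, extend equivariantly, send edges to geodesics, and fill triangles by geodesic cones. This is the required map. It also gives $E\le C|\rho|^2$. ∎

By (9), it follows that for large $R$
$$\operatorname{vol}\{|\rho|\le R\}\asymp R^{2N}. \tag{10}$$

### 4.2 The scaling limit

"Definable" means definable in the real exponential field. That structure is o-minimal [Wi], so every bounded definable function of $R$ has a limit as $R\to\infty$.

**Lemma 4.2.** *There are a finite disjoint union $\Omega$ of copies of $\mathbb R_{>0}^{2N}$, a nonzero measure $\nu$ that is a multiple of Lebesgue measure on each copy, and a definable map $\Omega\to\mathrm{Hit}$, $x\mapsto\rho_x$, with these properties.*

1. *The limit $n(x)=\lim_{R\to\infty}|\rho_{Rx}|/R$ exists and is finite, and $\nu\{n\le1\}<\infty$.*
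2. *Let $F_R$ be uniformly bounded Borel functions on $\mathrm{Hit}$, supported in $\{|\rho|\le CR\}$. If $F_R(\rho_{Rx})\to F(x)$ for $\nu$-almost every $x$, then*
$$R^{-2N}\int_{\mathrm{Hit}}F_R\,d\rho\longrightarrow\int_\Omega F\,d\nu .$$

*Proof.* By resolution of singularities, the Zariski closure of $\mathrm{Hit}$ has a smooth projective real model $Y$ with a simple normal crossings divisor $D$, such that $Y\setminus D$ is an open subset of $\mathfrak X$ on which $\omega^N$ and the $t_\gamma$, $\gamma\in\mathcal F$, are regular and nowhere zero.

Cover the compact manifold $Y(\mathbb R)$ by the interiors of finitely many semialgebraic analytic charts $y\in[-1,1]^{2N}$. Choose them so that $D$ lies in the coordinate hyperplanes, and $\omega^N$ and the $t_\gamma$ are monomials times units. Take a subordinate partition of unity.

Each open orthant of a chart is either contained in $\mathrm{Hit}$ or disjoint from it. On an orthant contained in $\mathrm{Hit}$, write $|y_i|=e^{-x_i}$, and let $\rho_x$ be the corresponding point. Then
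$$d\rho=u(y)\,e^{-\alpha\cdot x}dx,\qquad |\rho_x|=n(x)+O(1).$$
Here $u$ is continuous and positive on the closed cube, $\alpha\in\mathbb Z^{2N}$, and $n$ is the maximum of zero and finitely many linear forms.

By (10), every $\alpha_i$ is nonnegative, since otherwise the volume would grow exponentially. Also by (10), $e^{-\alpha\cdot x}$ is integrable on each set $\{n\le C\}$.

Let $p$ be the partition function of the chart. The contribution of the orthant to $R^{-2N}\int F_R\,d\rho$ is
$$\int F_R(\rho_{Rx})\,(pu)(e^{-Rx})\,e^{-R\alpha\cdot x}\,dx .$$
For $R\ge1$, the integrand is dominated by a multiple of $\mathbf 1_{\{n\le C'\}}e^{-\alpha\cdot x}$. So the contribution tends to zero unless $\alpha=0$ and $p(0)>0$.

Let $\Omega$ consist of the remaining orthants, with $\nu=(pu)(0)\,dx$. Dominated convergence proves (2). Finally, $\nu\ne0$ by the lower bound in (10). ∎

**Lemma 4.3.** *For every $x\in\Omega$, the limits*
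$$\mu_x=\lim_{R\to\infty}\frac{\mu_{\rho_{Rx}}}R,\qquad e_x(X)=\lim_{R\to\infty}\frac{E(X,\rho_{Rx})}{R^2}$$
*exist. The second is locally uniform in $X$.*

*Proof.* The rescaled currents have bounded intersection with $\mathcal F$, so they lie in a compact set. Their intersection with each closed curve is a bounded definable function of $R$, so it converges. This gives $\mu_x$.

For the energy, (F1) shows that it suffices to treat a dense set of $X$. Take $X$ to be a cover of the torus $\mathbb C/\mathbb Z[e^{i\pi/3}]$ branched only over $0$. Such surfaces are dense, by rational approximation in period coordinates for holomorphic one-forms.

Pull back the triangulation of the torus by equilateral triangles of side $1/k$. Define
$$E_k(\rho)=\inf_f\frac1{2\sqrt3}\sum_{\text{edges }[v,v']}d\big(f(v),f(v')\big)^2 .$$
The infimum is over equivariant maps from the lifted vertices to $\mathbb X$, and each edge of $X$ is counted once. The function $E_k$ is definable. We claim that
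$$E(X,\rho)\le E_k(\rho)\le(1+\varepsilon_k)E(X,\rho), \tag{11}$$
where $\varepsilon_k\to0$ independently of $\rho$. Since each $E_k(\rho_{Rx})/R^2$ converges, (11) proves the lemma.

An affine map from an equilateral triangle to a Euclidean triangle with sides $l_1,l_2,l_3$ has energy $\sum l_j^2/(4\sqrt3)$. Composing such maps with those of (F4) proves the first inequality.

For the second, let $f$ be the harmonic map. Let $\Pi$ be the fundamental parallelogram of $\frac1k\mathbb Z[e^{i\pi/3}]$, which has area $\sqrt3/(2k^2)$. For $z\in\Pi$, define $f_z(v)=f(v+z)$ if $v$ has distance more than $10/k$ from the cone points, and $f_z(v)=f(v)$ otherwise.

Let $u_1,u_2,u_3$ be unit vectors in the three edge directions. For an edge in direction $u_j$ with both ends of the first kind,
$$d\big(f_z(v),f_z(v')\big)^2\le k^{-2}\int_0^1|df(u_j)|^2(v+z+su_j/k)\,ds .$$
For fixed $s$ and $j$, the parallelograms $v+su_j/k+\Pi$ have disjoint interiors. After averaging over $z$, these edges therefore contribute at most
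$$\frac1{2\sqrt3}\cdot\frac2{\sqrt3}\int_X\sum_j|df(u_j)|^2=\frac12\int_X|df|^2=E .$$

The number of remaining edges is bounded independently of $k$. For each of them, the two sample points are at hyperbolic distance $o(1)$. By (F2), these edges contribute $o(1)E$. This proves (11). ∎

### 4.3 Almost every limit is binding

A current is *binding* if it has positive intersection with every nonzero current.

**Proposition 4.4.** *The current $\mu_x$ is binding for $\nu$-almost every $x$.*

*Proof.* **Step 1: short curves are rare.** Fix a simple closed geodesic $\gamma$ on $X_0$, with Dehn twist $T$. We claim that, for $R\ge1$ and $0<\varepsilon\le1$,
$$\operatorname{vol}\{|\rho|\le R,\ \ell_\rho(\gamma)\le\varepsilon R\}\le C_\gamma\,\varepsilon R^{2N}. \tag{12}$$
By dyadic summation, it suffices to prove this bound for
$$\Delta=\{|\rho|\le R,\ \varepsilon R/2<\ell_\rho(\gamma)\le\varepsilon R\}.$$

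Put $M=\lceil\varepsilon^{-2}\rceil$. Obtain $X_M$ from $X_0$ by inserting a flat cylinder of modulus $M$ along $\gamma$. For $\rho\in\Delta$, extend the map of Lemma 4.1 over this cylinder, independently of the height coordinate. This gives
$$E(X_M,\rho)\le CR^2+CM\varepsilon^2R^2\le C'R^2 .$$
For $1\le k\le M$, the twist $T^k$ is realized by a shear of the cylinder with bounded dilatation. By (F1), all the sets $T^k\Delta$ lie in $\{E(X_M,\cdot)\le C''R^2\}$. By (9), that set has volume $O(R^{2N})$, uniformly in $M$.

To bound the overlaps, we use the standard twisting inequality
$$|k|\,i(\mu,\gamma)\le C\big(i(\mu,\mathcal F)+i(T^k\mu,\mathcal F)\big). \tag{13}$$
We recall its proof. By density it suffices to take $\mu$ to be a closed geodesic. At each crossing with $\gamma$, project the lift of $\mu$ orthogonally to the lift of $\gamma$. Twisting changes the signed length of this projection by $k\ell_{X_0}(\gamma)+O(1)$. The length spent in the collar during the crossing is at least the absolute projected length minus $O(1)$. Now sum over the crossings, and use $i(\mu,\gamma)\le C\ell_{X_0}(\mu)$ and $\ell_{X_0}(\cdot)\asymp i(\cdot,\mathcal F)$.

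If $\rho$ and $T^k\rho$ both lie in $\Delta$, then (13) gives $|k|\le C/\varepsilon$. So each point belongs to $O(1/\varepsilon)$ of the $M$ sets $T^k\Delta$. Hence $M\operatorname{vol}\Delta\le C\varepsilon^{-1}R^{2N}$, which proves (12).

Apply Lemma 4.2 to products of continuous cutoff functions of $|\rho|/R$ and $\ell_\rho(\gamma)/(\varepsilon R)$, and let $\varepsilon\to0$. By (12) and homogeneity, $\nu\{i(\mu_x,\gamma)=0\}=0$. Thus almost every $\mu_x$ has positive intersection with every simple closed curve.

**Step 2: laminations are rare.** A current that meets every simple closed curve is either binding or a measured lamination. This theorem is due to Erlandsson–Mondello [EM] and, independently, Burger–Iozzi–Parreau–Pozzetti.

Let $\bar\nu$ be the image of $\nu$ under $x\mapsto\mu_x$. It has three properties.

- It is locally finite, because $n(x)\asymp i(\mu_x,\mathcal F)$.
- It is homogeneous of degree $2N$, because $\mu_{tx}=t\mu_x$.
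- It is $\mathrm{Mod}$-invariant. Indeed, for continuous compactly supported $F$, Lemma 4.2 gives $\int F\,d\bar\nu=\lim R^{-2N}\int F(\mu_\rho/R)\,d\rho$.

By Step 1, the restriction of $\bar\nu$ to measured laminations is carried by laminations meeting every simple closed curve. By Lindenstrauss–Mirzakhani [LM], every locally finite invariant measure with this property is a multiple of Thurston measure.

Thurston measure is homogeneous of degree $6g-6$. Since $G$ has rank at least two, $2N>6g-6$. So the restriction is zero. ∎

### 4.4 Proof of Theorem C

Let $\mu_x$ be binding. The space of projective currents is compact and intersection is continuous. So for all large $R$ and all closed curves $\gamma$,
$$\ell_{\rho_{Rx}}(\gamma)\ge c_xR\,\ell_{X_0}(\gamma),\qquad c_x>0 .$$
For simple $\gamma$, the length–area inequality on an embedded annulus gives
$$E(X,\rho)\ge C^{-1}\,\ell_\rho(\gamma)^2/\operatorname{Ext}_X(\gamma).$$
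We also have $\operatorname{Ext}_{X_0}(\gamma)\le C\ell_{X_0}(\gamma)^2$. Kerckhoff's formula [Ke] states that $\sup_\gamma\operatorname{Ext}_{X_0}(\gamma)/\operatorname{Ext}_X(\gamma)=e^{2d(X_0,X)}$. Combining these facts,
$$E(X,\rho_{Rx})/R^2\ge c_x'\,e^{2d(X_0,X)},\qquad c_x'>0 .$$

Thus the rescaled energies are uniformly proper. By Lemma 4.3,
$$\frac{\mathcal A(\rho_{Rx})}{R^2}\to\mathcal A_\infty(x):=\min_{\mathcal T}e_x,\qquad I_{R^2}(\rho_{Rx})\to I_\infty(x):=\int_{\mathcal T}(2-e_x)_+\,dX<\infty .$$
By Proposition 4.4, this holds for almost every $x$. The function $\mathcal A_\infty$ is homogeneous of degree two, so $\nu\{\mathcal A_\infty=1\}=0$.

Define
$$F_R(X,\rho)=\frac{(2-E(X,\rho)/R^2)_+}{I_{R^2}(\rho)}\quad\text{if }\mathcal A(\rho)\le R^2,$$
and $F_R=0$ otherwise. Its integral over $\mathcal T$ is the indicator function of $\{\mathcal A\le R^2\}$. So (3) gives
$$\frac{V(R^2)}{R^{2N}}=\int_{\mathcal M_g}\Big(R^{-2N}\int_{\mathrm{Hit}}F_R(X,\rho)\,d\rho\Big)dX .$$

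By (2), $F_R$ is bounded by $2/c_g$. It is supported in $\{E\le2R^2\}$. By (9), the expression in parentheses is bounded uniformly in $X$ and $R$. By Lemmas 4.1 and 4.2, it converges for each $X$. Since $\mathcal M_g$ has finite volume, dominated convergence gives
$$\lim_{R\to\infty}\frac{V(R^2)}{R^{2N}}=c:=\int_{\mathcal M_g}\int_{\{\mathcal A_\infty<1\}}\frac{(2-e_x(X))_+}{I_\infty(x)}\,d\nu(x)\,dX<\infty .$$

For each $X$, the integrand is positive almost everywhere on $\{x:e_x(X)<1\}$. This set has positive measure, because $\nu\ne0$ and $e_{tx}=t^2e_x$. Hence $c>0$.

The asymptotics of $Z_{\mathrm{Hit}}$ follow from $Z_{\mathrm{Hit}}(t)=t\int_0^\infty V(a)e^{-ta}\,da$. ∎
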